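\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\OT}{\cE_{\rm OT}}
\newcommand{\ZPO}{\cE_{\rm ZPO}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Zero-point oscillations in the Levy-Lieb functional]{Zero-point oscillations in the semi-classical limit of the Levy-Lieb functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

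\begin{document}

\begin{abstract}
Lewin has shown that the mixed-state Levy-Lieb functional exceeds its optimal transport limit by at most a multiple of $\hbar$. Gori-Giorgi, Vignale and Seidl predicted the coefficient of $\hbar$, and Colombo, Di Marino and Stra confirmed their formula for a class of two-particle densities on the line. We prove it for every density of finite kinetic energy, in every dimension and for any number of particles. The states may be pure or mixed, bosonic or fermionic, with or without spin, and nothing is assumed on the Kantorovich potential. We also show that the conjectured bound $O(\hbar^{3/2})$ on the remainder is false in general.
\end{abstract}

\maketitle

\section{Refining the Bindini-De Pascale construction}\label{sec:smoothing}

Fix $d\geq1$, $N\geq2$ and a probability density $\rho$ on $\R^d$ with $\sqrt\rho\in H^1(\R^d)$. In particular $\nabla\rho\in L^1$. By a \emph{plan} we mean a symmetric probability measure on $(\R^d)^N$ whose one-particle marginal is $\rho$. Our goal, reached in Theorem~\ref{thm:main} below, is to find the term of order $\hbar$ in the lowest energy of $N$ electrons with density $N\rho$. For this we have to spread a singular plan by a Gaussian whose covariance varies from point to point, without altering $\rho$.

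Constants $C,c>0$ depend only on $d$, $N$, $\rho$ and on auxiliary functions fixed once and for all. For $f\geq0$ we write $I(f)=\int|\nabla\sqrt f|^2$, which is $+\infty$ unless $\sqrt f\in H^1$. This functional is one-homogeneous and convex~\cite[Thm.~7.8]{LieLos}. Hence it is subadditive, and convolution with a probability measure does not increase it. Moreover, a symmetric $f$ on $(\R^d)^N$ with marginal $\nu$ satisfies $NI(\nu)\leq I(f)$, see~\cite{Lieb}.

We first recall the regularization of Bindini and De Pascale~\cite{BinPas}, in probabilistic terms. Let $\chi\geq0$ be smooth, radial and supported in the unit ball of $\R^d$, with $\int\chi^2=1$. Let $\ell>0$ and let $Z=(z_1,\dots,z_N)$ be distributed according to a plan. Set
\begin{equation}\label{eq:BDP}
z_j'=z_j+\ell\zeta_j,\qquad x_j=z_j'+\ell\zeta_j'.
\end{equation}
Here the $\zeta_j$ are independent, with density $\chi^2$. Conditionally on all the previous variables, the $\zeta_j'$ are independent, with densities
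$$k(z_j',v)=\frac{\rho(z_j'+\ell v)\chi(v)^2}{\rho_\ell(z_j')},\qquad \rho_\ell(z)=\int\rho(z+\ell v)\chi(v)^2\,dv.$$
Since $z'_j$ has density $\rho_\ell$, the pair $(x_j,\zeta_j')$ has density $\rho(x)\chi(v)^2$. The law $\bQ$ of $X=(x_1,\dots,x_N)$ is therefore a plan, and $|x_j-z_j|\leq2\ell$. Differentiating the conditional density of $X$ given $Z'$ and averaging over $Z'$, we find $\nabla\bQ=2\,\bE[\Sigma\,|\,X]\,\bQ$, where
\begin{equation}\label{eq:score}
\Sigma_j=\frac{\nabla\sqrt\rho}{\sqrt\rho}(x_j)+\frac1\ell\,\frac{\nabla\chi}{\chi}(\zeta_j').
\end{equation}
This gives the bound of~\cite{BinPas},
\begin{equation}\label{eq:BDP-bound}
I(\bQ)=\bE\big|\bE[\Sigma\,|\,X]\big|^2\leq\bE|\Sigma|^2=N\big(I(\rho)+\ell^{-2}I(\chi^2)\big).
\end{equation}

As observed by Lewin~\cite{Lewin}, this construction produces an energy of the correct order. It cannot be expected to give the correct constant, because it spreads every configuration isotropically. Superpositions of anisotropic Gaussians were used by Colombo, Di Marino and Stra~\cite{ColMarStr-21}, who restored the marginal for $d=1$ and $N=2$ with the help of the optimal map. We restore it instead by one step of the Metropolis algorithm~\cite{Metropolis}, performed by each particle separately. This requires no information on the plan.

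Let $\bP$ be a plan, $G\subset(\R^d)^N$ a symmetric Borel set, $R>0$ and $0<\delta\leq1$. Let $(g_Y)_{Y\in G}$ be a measurable family of \emph{even} probability densities on $\R^{dN}$, supported in the ball of radius $R$, such that $g_{\sigma Y}(\sigma\xi)=g_Y(\xi)$ for all permutations $\sigma$ of the particles. Draw $Y$ according to $\bP$. Then draw $\xi$ according to $g_Y$ if $Y\in G$, and put $\xi=0$ otherwise.

On the event $\{Y\in G\}$ the pairs $(y_j,\xi_j)$ all have the same law. It is absolutely continuous on $\R^{2d}$, since $\rho$ and the $g_Y$ are. Its density $p$ can be chosen so that $p(y,-v)=p(y,v)$. For $\eps>0$ we let, independently for each $j$,
\begin{equation}\label{eq:Metropolis}
z_j=y_j+\eps\xi_j\quad\text{with probability}\quad\min\left\{1,\frac{p(y_j+\eps\xi_j,\xi_j)}{p(y_j,\xi_j)}\right\},
\end{equation}
and $z_j=y_j$ otherwise. If $Y\notin G$ we put $Z=Y$. Finally we apply~\eqref{eq:BDP} with $\ell=\delta\eps$. We write the outcome as $X=Y+\eps\,\Xi^\eps$ and call $\bQ_\eps$ its law. We shall compare $\Xi^\eps$ with
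$$\Xi^0=\xi+\delta\zeta+\delta\zeta^0,$$
where $\zeta^0$ is a copy of $\zeta$, independent of everything else.

\begin{theorem}[Estimates on $\bQ_\eps$]\label{thm:smoothing}
The laws of $Z$ and $X$ are plans, and we have $|\Xi^\eps_j|\leq R\,\mathbf 1_G(Y)+2\delta$. As $\eps\to0$, the law of $(Y,\Xi^\eps)$ converges in total variation to that of $(Y,\Xi^0)$, and
\begin{equation}\label{eq:kinetic}
\limsup_{\eps\to0}\eps^2I(\bQ_\eps)\leq\int_GI(g_Y)\,d\bP(Y)+\frac{NI(\chi^2)}{\delta^2}\,\bP(G^c).
\end{equation}
\end{theorem}

\begin{proof}
For a bounded function $F$, the expectation of $F(z_j)-F(y_j)$ equals
$$\iint\big(F(y+\eps v)-F(y)\big)\min\big\{p(y,v),p(y+\eps v,v)\big\}\,dy\,dv.$$
The substitution $(y,v)\mapsto(y+\eps v,-v)$ changes the sign of this integral, so it vanishes. The whole procedure commutes with permutations. Thus the law of $Z$ is a plan, and so is $\bQ_\eps$. The bound on $\Xi^\eps$ is immediate.

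The move of particle $j$ is rejected with probability
$$\iint\big(p(y,v)-p(y+\eps v,v)\big)_+\,dy\,dv.$$
This tends to $0$, by density of $C_c(\R^{2d})$ in $L^1(\R^{2d})$. Hence $Z=Y+\eps\xi$ with probability tending to one. Next, replacing $\zeta'$ by $\zeta^0$ changes the joint law of all the variables, in total variation, by at most
\begin{align*}
\sum_{j}\bE\int|k(z_j',v)-\chi(v)^2|\,dv&=N\iint|\rho(z+\ell v)-\rho_\ell(z)|\,\chi(v)^2\,dv\,dz\\
&\leq2N\ell\,\|\nabla\rho\|_{L^1}.
\end{align*}
It follows that
\begin{equation}\label{eq:TV}
(Y,\Xi^\eps,\zeta')\longrightarrow(Y,\Xi^0,\zeta^0)\quad\text{in total variation.}
\end{equation}

Put $\gamma(\zeta)=\big((\nabla\chi/\chi)(\zeta_j)\big)_{j=1}^N$. Since $X$ is a function of $(Y,\Xi^\eps)$, \eqref{eq:score} and the first equality in~\eqref{eq:BDP-bound} give
$$\eps\sqrt{I(\bQ_\eps)}\leq\eps\sqrt{NI(\rho)}+\delta^{-1}\big\|\bE[\gamma(\zeta')\,|\,Y,\Xi^\eps]\big\|_{L^2}.$$
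We claim that the last norm converges to $\|\bE[\gamma(\zeta^0)\,|\,Y,\Xi^0]\|_{L^2}$. For random variables $A,B$ with $|A|\leq M$ we have
$$\big\|\bE[A\,|\,B]\big\|_{L^2}^2=\sup_{|b|\leq M}\bE\big[2A\cdot b(B)-|b(B)|^2\big],$$
and the right side is continuous with respect to the law of $(A,B)$ in total variation. By~\eqref{eq:TV}, the claim holds if $\nabla\chi/\chi$ is replaced by a bounded truncation. Each $\zeta_j'$ has density exactly $\chi^2$, so the $L^2$ error of the truncation does not depend on $\eps$ and can be made arbitrarily small. The claim follows.

Let $f_Y$ be the conditional density of $\Xi^0$ given $Y$. The differentiation which led to~\eqref{eq:score} now shows that
$$\delta^{-2}\big\|\bE[\gamma(\zeta^0)\,|\,Y,\Xi^0]\big\|_{L^2}^2=\int I(f_Y)\,d\bP(Y).$$
As convolution does not increase $I$, we have $I(f_Y)\leq N\delta^{-2}I(\chi^2)$ for all $Y$, and $I(f_Y)\leq I(g_Y)$ for $Y\in G$. This proves~\eqref{eq:kinetic}.
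\end{proof}

\section{From plans to pure fermionic states}\label{sec:fermions}

We denote
$$W(X)=\sum_{j<k}\frac1{|x_j-x_k|},\qquad m(X)=\min_{j<k}|x_j-x_k|.$$
In dimension $d\geq3$ there is no continuous antisymmetric phase on $\{m\geq\alpha\}$, by the Borsuk-Ulam theorem. This is why mixed states were used in~\cite{Lewin}. Pure states were then reached by Cotar, Friesecke and Kl\"uppelberg~\cite{CotFriKlu-18}, by inserting nodes and correcting the density. We need a quantitative statement. We take the two-dimensional phase recalled in~\cite{Lewin} and compose it with a projection on a random plane. Its singular set has codimension two, so that cutting it out costs only a logarithm.

\begin{theorem}[Cost of antisymmetry]\label{thm:fermions}
Let $\bQ$ be a plan with $I(\bQ)<\infty$ and let $0<s\leq1/2$. There is an antisymmetric $\Psi\in H^1(\R^{dN},\C)$ such that $|\Psi|^2$ is a plan and
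$$\int|\nabla\Psi|^2\leq I(\bQ)+C|\log s|,\qquad\int W|\Psi|^2\leq\int W\bQ+Cs^2.$$
\end{theorem}

The mass that we cut out will be put back by means of the next lemma. It relies on Seidl's one-dimensional arrangement~\cite{Seidl}. Related ways of rearranging a small part of a plan appear in~\cite{CotFriKlu-18,ColMarStr-21,MarGerNen}.

\begin{lemma}\label{lem:separation}
There are $a,C_0>0$, depending only on $\rho$ and $N$, with the following property. Let $\bQ_0,\bQ_1$ be symmetric non-negative measures whose sum is a plan, let $\tau$ be the mass of $\bQ_1$, and let $e\in\R^d$ be a unit vector. Then there are $\kappa\in[0,1]$ and a symmetric measure $\Pi\geq0$, carried by $\{|(x_j-x_k)\cdot e|\geq a,\ \forall j\neq k\}$, such that $(1-\kappa)\bQ_0+\Pi$ is a plan and
$$\int W\,d\Pi\leq C_0\tau,\qquad I(\Pi)\leq I(\bQ_1)+\kappa I(\bQ_0)+C.$$
\end{lemma}

\begin{proof}
Since $\rho\in L^1$, we can choose $a$ so that every slab of width $2a$, in any direction, has $\rho$-mass at most $1/(4N)$. We may assume $\tau>0$. Let $\kappa=\min(1,2N\tau)$ and let $\nu_1$ be the marginal of $\bQ_1$. The marginal of $\bQ_1+\kappa\bQ_0$ is $\nu=(1-\kappa)\nu_1+\kappa\rho$. Its mass satisfies $\kappa\leq|\nu|\leq(2N+1)\tau$. A slab of width $2a$ has $\nu$-mass at most
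$$(1-\kappa)\tau+\frac\kappa{4N}\leq\frac{3\kappa}{4N}<\frac{|\nu|}N.$$

Let $t(\cdot)$ be the quantile function of $x\cdot e$ under $\nu/|\nu|$. Draw $q$ uniformly in $(0,1/N)$ and put $t_j=t(q+(j-1)/N)$. By the last inequality, $t_{j+1}-t_j\geq2a$. Draw $x_j$ from the conditional law of $\nu$ given $x\cdot e=t_j$, and permute the $x_j$ at random. The resulting law is symmetric and has marginal $\nu/|\nu|$. Apply~\eqref{eq:BDP} to it, with $\nu/|\nu|$ in place of $\rho$ and $\ell=a/4$, and multiply by $|\nu|$. This defines $\Pi$.

Its marginal is $\nu$. Each particle has moved by at most $a/2$, which gives the support property and the first bound, with $C_0=\binom N2(2N+1)/a$. By~\eqref{eq:BDP-bound}, $I(\Pi)\leq NI(\nu)+C\leq I(\bQ_1+\kappa\bQ_0)+C$.
\end{proof}

From now on we fix $\alpha>0$ such that $2\alpha C_0<1$.

\begin{proof}[Proof of Theorem~\ref{thm:fermions}]
For $d\geq2$, let $(e,e')$ be a uniformly distributed orthonormal pair and define $L:\R^d\to\C$ by $Lx=x\cdot e+i\,x\cdot e'$. For $d=1$ take $e=1$ and $Lx=x$. Put $m_L(X)=\min_{j<k}|L(x_j-x_k)|$.

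For a unit vector $\omega$, the probability that $|L\omega|\leq t$ is at most $Ct^2$. Indeed, it equals $1-(1-t^2)^{(d-2)/2}$ for $d\geq3$ and $t<1$, and $|L\omega|=1$ for $d\leq2$. Consequently, when $m(X)\geq\alpha$, the probability that $m_L(X)\leq t$ is at most $Ct^2$. The quantities
$$J_1=\int_{\{m\geq\alpha,\ m_L\leq2s\alpha\}}\bQ,\qquad J_2=\int_{\{m\geq\alpha,\ m_L\geq s\alpha\}}\frac{\bQ}{m_L^2}$$
thus have expectations bounded by $Cs^2$ and $C|\log s|$. By Markov's inequality we can fix $L$ such that $J_1\leq Cs^2$ and $J_2\leq C|\log s|$.

Let $\varphi$ be equal to $\pi/2$ on $[0,1]$, to $0$ on $[2,\infty)$, and affine in between. Set
$$\vartheta=\max\Big\{\varphi\Big(\frac m\alpha\Big),\varphi\Big(\frac{m_L}{s\alpha}\Big)\Big\},\qquad\bQ_0=(\cos\vartheta)^2\,\bQ,\qquad\bQ_1=(\sin\vartheta)^2\,\bQ.$$
Since $\vartheta$ is constant on $\{m<\alpha\}$,
$$I(\bQ_0)+I(\bQ_1)=I(\bQ)+\int|\nabla\vartheta|^2\bQ\leq I(\bQ)+C+Cs^{-2}J_1\leq I(\bQ)+C.$$
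The plan $\bQ'=(1-\kappa)\bQ_0+\Pi$ of Lemma~\ref{lem:separation} therefore satisfies $I(\bQ')\leq I(\bQ)+C$. On $\{m<2\alpha\}$ we have $W\geq C_0$, and the mass of $\bQ_1$ outside this set is at most $J_1$. Hence
$$\int W\bQ'\leq\int W\bQ_0+C_0\tau\leq\int W\bQ_0+\int W\bQ_1+C_0J_1\leq\int W\bQ+Cs^2.$$

We finally take
$$\Psi=U\sqrt{\bQ'},\qquad U(X)=\prod_{j<k}\frac{L(x_j-x_k)}{|L(x_j-x_k)|}.$$
The function $U$ is antisymmetric and has modulus one, and $|\nabla U|\leq C/m_L$. Now $\bQ_0$ is carried by $\{m\geq\alpha,\ m_L\geq s\alpha\}$ and $\Pi$ by $\{m_L\geq a\}$. Thus $\Psi\in H^1$ and
$$\int|\nabla\Psi|^2=I(\bQ')+\int|\nabla U|^2\bQ'\leq I(\bQ)+C+CJ_2.$$
This is the stated bound.
\end{proof}

\section{Semiclassical expansion of the Levy-Lieb functional}\label{sec:expansion}

The Levy-Lieb functional~\cite{Levy,Lieb} for pure states of spinless fermions is
$$\cE_\hbar(\rho)=\inf\left\{\int\hbar^2|\nabla\Psi|^2+W|\Psi|^2\ :\ \Psi\text{ antisymmetric},\ |\Psi|^2\text{ a plan}\right\}.$$
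Its bosonic and classical counterparts are
$$\cE^B_\hbar(\rho)=\inf_{\bQ\text{ plan}}\left\{\hbar^2I(\bQ)+\int W\bQ\right\},\qquad\OT(\rho)=\min_{\bP\text{ plan}}\int W\,d\bP.$$
The position density $\bQ$ of any state $\Gamma$ satisfies $I(\bQ)\leq\tr(-\Delta)\Gamma$, and a spinless wavefunction can be given a fully polarized spin. The functionals defined with mixed states, or with spin, are thus all between $\cE_\hbar^B$ and $\cE_\hbar$. This includes the one studied in~\cite{Lewin}, where the parameter is $\eta=\hbar^2$.

To define the next coefficient we need some known facts on $\OT$, for which we refer to~\cite{ButChaPas,ColMarStr-19}. Here is a short derivation in the form that we use. Let $\widetilde W\leq W$ be obtained by replacing $1/|x|$ with a smooth radial non-increasing function which equals $1/|x|$ for $|x|\geq\alpha$. A plan minimizing $\int\widetilde W\,d\bP$ gives no mass to $\{m<2\alpha\}$. Otherwise, Lemma~\ref{lem:separation}, with $\bQ_1$ its restriction to this set, would lower the cost by at least $(1/(2\alpha)-C_0)\tau>0$. Hence $W$ and $\widetilde W$ have the same minimal cost and the same optimal plans, and these are carried by $\{m\geq2\alpha\}$.

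As $\widetilde W$ is bounded and continuous, Kellerer's duality theorem~\cite{Kellerer} provides $u_1,\dots,u_N\in L^1(\rho)$ with $\sum u_j(x_j)\leq\widetilde W(X)$ everywhere and $\sum\int u_j\rho=\OT(\rho)$. Replace in turn each $u_j(x_j)$ by the infimum of $\widetilde W(X)-\sum_{k\neq j}u_k(x_k)$ over the other variables. The $u_j$ become bounded, Lipschitz and semiconcave. Their average $u$ has the same properties, and
\begin{equation}\label{eq:V}
V(X):=\widetilde W(X)-\sum_{j=1}^Nu(x_j)\geq0,\qquad N\int u\rho=\OT(\rho).
\end{equation}
A plan is optimal if and only if it is carried by $\{V=0\}$.

By Alexandrov's theorem~\cite[Thm.~14.25]{Villani}, at every point of a Borel set $A\subset\R^d$ of full measure, $u$ has a second-order Taylor expansion and $\nabla u$ has a first-order one, with the same matrix $D^2u$. So $V$ has a Hessian $H(X)$ at every $X\in A^N$, that is, almost everywhere for every plan. We define
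\begin{equation}\label{eq:ZPO}
e_0(X)=\tr\sqrt{\frac{H(X)_+}2},\qquad\ZPO(\rho)=\inf_{\bP\text{ optimal}}\int e_0\,d\bP.
\end{equation}
If $\bP$ is optimal, then $\nabla V=0$ and $H\geq0$ hold $\bP$-almost everywhere. In that case $e_0$ is the bottom of the spectrum of $-\Delta_\xi+\frac12H\xi\cdot\xi$. The relation $\nabla u(x_1)=\nabla_{x_1}W(X)$ determines $\nabla u$ almost everywhere on $\{\rho>0\}$. Looking at points of density one, we see that it also determines $D^2u$ there. Thus~\eqref{eq:ZPO} does not depend on the choice of $u$.

\begin{theorem}[Zero-point oscillations]\label{thm:main}
Let $d\geq1$, $N\geq2$, and let $\rho$ be any probability density with $\sqrt\rho\in H^1(\R^d)$. The infimum in~\eqref{eq:ZPO} is attained, we have $0<\ZPO(\rho)<\infty$, and
\begin{equation}\label{eq:main}
\cE_\hbar(\rho)=\OT(\rho)+\hbar\,\ZPO(\rho)+o(\hbar)\qquad\text{as }\hbar\to0.
\end{equation}
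Moreover, for $0<\hbar\leq1/2$,
\begin{equation}\label{eq:statistics}
0\leq\cE_\hbar(\rho)-\cE_\hbar^B(\rho)\leq C\hbar^2|\log\hbar|,
\end{equation}
so that~\eqref{eq:main} also holds for bosons, for mixed states and with spin. In all these cases, if a family of states realizes the infimum up to $o(\hbar)$, then every narrow limit point of their position densities is a minimizer of~\eqref{eq:ZPO}.
\end{theorem}

The expansion~\eqref{eq:main} was derived formally by Gori-Giorgi, Vignale and Seidl~\cite{GorVigSei}. The leading term was established in~\cite{CotFriKlu-13,BinPas,Lewin,CotFriKlu-18}, and an error $O(\hbar)$ for mixed states in~\cite{Lewin}. Since $\ZPO(\rho)>0$, that rate is optimal for every $\rho$.

The closest result is that of Colombo, Di Marino and Stra~\cite{ColMarStr-21}, who work without the antisymmetry constraint. They proved the lower bound in~\eqref{eq:main} when $V$ is $C^2$ near its zero set. They proved the upper bound for $d=1$, $N=2$ and a positive $C^1$ density for which $u''$ is bounded, which is essentially a heavy-tail condition. The general case was left there as an open problem. We follow them in using Gaussian profiles for the upper bound and a local harmonic approximation for the lower bound. For a related expansion, with the entropy in place of $I$, see~\cite{NenPasPegToc}.

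\begin{proof}
The bound~\eqref{eq:statistics} is Theorem~\ref{thm:fermions} with $s=\hbar$. It remains to study $\cE^B_\hbar$. We put $\eps=\sqrt\hbar$. By~\eqref{eq:V}, every plan satisfies
\begin{equation}\label{eq:F}
\frac1\hbar\left(\hbar^2I(\bQ)+\int W\bQ-\OT(\rho)\right)\geq\mathcal F_\eps(\bQ):=\eps^2I(\bQ)+\eps^{-2}\int V\bQ,
\end{equation}
with equality if $\bQ$ is carried by $\{m\geq\alpha\}$.

\medskip
\noindent\emph{Step 1. An averaged bound on the potential.}
The function $V$ is only semiconvex and may have kinks. To control them we introduce, for $y\in A$,
$$b_r(y)=\sup_{|h|\leq r}|u(y+h)-u(y)-\nabla u(y)\cdot h|,$$
and we show that
\begin{equation}\label{eq:average}
\int b_r\,\rho\leq Cr^2\qquad\text{for all }r>0.
\end{equation}
By semiconcavity, $h\mapsto u(y)+\nabla u(y)\cdot h+C|h|^2-u(y+h)$ is convex and non-negative. Its supremum on the ball $B_r$ is then at most $2^d$ times its average on $B_{2r}$. This gives
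$$b_r(y)\leq Cr^2+2^{d-1}\fint_{B_{2r}}\big(2u(y)-u(y+h)-u(y-h)\big)\,dh.$$
Now~\eqref{eq:average} follows from
\begin{multline*}
\int\rho(y)\big(2u(y)-u(y+h)-u(y-h)\big)\,dy\\
=\int\big(\rho(y+h)-\rho(y)\big)\big(u(y+h)-u(y)\big)\,dy\leq|h|^2\|\nabla\rho\|_{L^1}\|\nabla u\|_{L^\infty}.
\end{multline*}
By Fatou's lemma $\int\|D^2u\|\rho\leq C$. Hence $\int\|H\|\,d\bP\leq C$ for every plan, and $\ZPO(\rho)<\infty$. We also record that, if $Y\in A^N$ and $V(Y)=0$, then
\begin{equation}\label{eq:Taylor}
V(X)\leq Cr^2+\sum_{j=1}^Nb_r(y_j)\qquad\text{whenever }\max_j|x_j-y_j|\leq r.
\end{equation}

\medskip
\noindent\emph{Step 2. Upper bound.}
Let $\bP$ be an optimal plan, $0<\delta,\theta\leq1$ and $\Lambda>0$. Define
$$G=\Big\{Y\in A^N\ :\ V(Y)=0,\ \ \sup_{r>0}r^{-2}b_r(y_j)\leq\Lambda\ \text{ for all }j\Big\}.$$
The supremum is finite at every point of $A$, so $\bP(G^c)\to0$ as $\Lambda\to\infty$. On $G$ the matrix $H$ is non-negative and bounded. Let $M_Y=\sqrt{H(Y)/2}+\theta$. The Gaussian probability density $g$ proportional to $e^{-M_Y\xi\cdot\xi}$ satisfies
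$$I(g)=\frac12\tr M_Y,\qquad\frac12\int H(Y)\xi\cdot\xi\;g(\xi)\,d\xi=\frac14\tr\big(H(Y)M_Y^{-1}\big)\leq\frac12\tr M_Y.$$
Multiply $\sqrt g$ by a smooth radial cut-off at scale $R$, square and normalize, and call the result $g_Y$. The $M_Y$ stay in a compact set of positive definite matrices. We can therefore fix $R$ so large that
\begin{equation}\label{eq:Gaussian}
I(g_Y)+\frac12\int H(Y)\xi\cdot\xi\;g_Y(\xi)\,d\xi\leq e_0(Y)+(dN+1)\theta\qquad\text{for all }Y\in G.
\end{equation}
These $g_Y$ meet the requirements of Section~\ref{sec:smoothing}. For small $\eps$ the plan $\bQ_\eps$ of Theorem~\ref{thm:smoothing} is carried by $\{m\geq\alpha\}$, and it gives equality in~\eqref{eq:F}.

If $Y\notin G$, the particles move by at most $2\delta\eps$. From~\eqref{eq:Taylor} and~\eqref{eq:average} we get
$$\eps^{-2}\,\bE\big[\mathbf 1_{G^c}(Y)V(X)\big]\leq C\delta^2.$$
On the set where $Y\in G$ and $\max_j|\Xi_j|\leq R+2$, the functions $\eps^{-2}V(Y+\eps\Xi)$ are uniformly bounded, by~\eqref{eq:Taylor}. They converge pointwise to $\frac12H(Y)\Xi\cdot\Xi$. Convergence in total variation, followed by dominated convergence, yields
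\begin{align*}
\lim_{\eps\to0}\eps^{-2}\,\bE\big[\mathbf 1_G(Y)V(X)\big]&=\frac12\bE\big[\mathbf 1_G(Y)\,H(Y)\Xi^0\cdot\Xi^0\big]\\
&\leq\frac12\bE\big[\mathbf 1_G(Y)\,H(Y)\xi\cdot\xi\big]+C\delta^2.
\end{align*}
In the last line we used that $\zeta+\zeta^0$ is bounded, centered and independent of $(Y,\xi)$, and that $\int\|H\|\,d\bP\leq C$. Adding~\eqref{eq:kinetic} and using~\eqref{eq:Gaussian}, we arrive at
$$\limsup_{\hbar\to0}\frac{\cE_\hbar^B(\rho)-\OT(\rho)}\hbar\leq\int e_0\,d\bP+C\big(\theta+\delta^2+\delta^{-2}\bP(G^c)\big),$$
where $C$ does not depend on $\theta,\Lambda,\delta$. We let $\theta\to0$, then $\Lambda\to\infty$, then $\delta\to0$. After optimizing over $\bP$, the limsup is at most $\ZPO(\rho)$.

\medskip
\noindent\emph{Step 3. Lower bound.}
Let $\eps\to0$ along a sequence, and let $\bQ_\eps$ now be arbitrary plans with $\mathcal F_\eps(\bQ_\eps)$ bounded. Plans are tight, so we may assume that $\bQ_\eps$ converges narrowly to a plan $\bP$. Then $\int V\,d\bP=0$ and $\bP$ is optimal. We prove that
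\begin{equation}\label{eq:liminf}
\liminf_{\eps\to0}\mathcal F_\eps(\bQ_\eps)\geq\int e_0\,d\bP.
\end{equation}

Fix $R>0$ and let $\mu_\eps(X)\geq0$ be the first Dirichlet eigenvalue of
$$-\Delta_\xi+\eps^{-2}V(X+\eps\xi)$$
in the ball $B_{2R}\subset\R^{dN}$. We localize as in~\cite{Simon}. Let $\phi$ be a smooth $L^2$-normalized function supported in the unit ball of $\R^{dN}$, and $\phi_Z(X)=(R\eps)^{-dN/2}\phi((X-Z)/(R\eps))$. Then
$$\mathcal F_\eps(\bQ_\eps)=\int\mathcal F_\eps(\phi_Z^2\bQ_\eps)\,dZ-R^{-2}\int|\nabla\phi|^2.$$
The support of $\phi_Z$ lies in the ball of radius $2R\eps$ around any of its points. Hence $\mathcal F_\eps(\phi_Z^2\bQ_\eps)\geq\int\mu_\eps\phi_Z^2\bQ_\eps$, and
\begin{equation}\label{eq:IMS}
\mathcal F_\eps(\bQ_\eps)\geq\int\mu_\eps\bQ_\eps-CR^{-2}.
\end{equation}

Let $\theta>0$. The theorems of Egorov and Lusin give a compact set $K\subset A$ with $\int_{K^c}\rho\leq\theta$, on which $D^2u$ is continuous and the second-order Taylor expansion of $u$ is uniform. We claim that
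\begin{equation}\label{eq:claim}
\mu_\eps\geq e_0-o(1)\quad\text{uniformly on }K^N.
\end{equation}
If this fails, there are points $X_\eps\to X$ in $K^N$ with $\limsup\mu_\eps(X_\eps)<e_0(X)$, along a subsequence. Locally uniformly in $\xi$,
$$0\leq\eps^{-2}V(X_\eps+\eps\xi)=c_\eps+v_\eps\cdot\xi+\tfrac12H(X)\xi\cdot\xi+o(1),$$
for some $c_\eps\geq0$ and $v_\eps\in\R^{dN}$. Taking $|\xi|=4R$ gives $4R|v_\eps|\leq c_\eps+O(1)$. The potential is then at least $c_\eps/2-O(1)$ on $B_{2R}$. Since $\mu_\eps(X_\eps)$ is bounded, so are $c_\eps$ and $v_\eps$. Along a further subsequence the potentials converge locally uniformly to a polynomial $q$ with Hessian $H(X)$, which is non-negative on the whole space. Such a polynomial is of the form $\frac12H(X)(\xi-\xi_0)\cdot(\xi-\xi_0)+\min q$, with $H(X)\geq0$. Therefore $-\Delta+q\geq e_0(X)$, and $\liminf\mu_\eps(X_\eps)\geq e_0(X)$. This contradiction proves~\eqref{eq:claim}.

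For $M>0$, the restriction of $\min(e_0,M)$ to $K^N$ extends to a continuous function with values in $[0,M]$. Every plan gives mass at most $N\theta$ to the complement of $K^N$. From~\eqref{eq:IMS} and~\eqref{eq:claim} we thus obtain
$$\liminf_{\eps\to0}\mathcal F_\eps(\bQ_\eps)\geq\int\min(e_0,M)\,d\bP-2NM\theta-CR^{-2}.$$
Letting $\theta\to0$ and then $M,R\to\infty$ proves~\eqref{eq:liminf}.

\medskip
\noindent\emph{Step 4. Conclusion.}
Apply~\eqref{eq:liminf} to the position densities of states which are optimal up to $o(\hbar)$, and compare with Step~2. This gives the expansion, and shows that every limit point $\bP$ is a minimizer of~\eqref{eq:ZPO}. On the support of $\bP$, an off-diagonal block of $H$ is minus the Hessian of $1/|x|$ at $x_1-x_2$, which is not zero. As $H\geq0$, we have $e_0>0$ $\bP$-almost everywhere, and $\ZPO(\rho)>0$.
\end{proof}

\begin{remark}
The same proof applies to all the Riesz interactions $|x|^{-s}$ with $s>0$, after changing the values of $C_0$ and $\alpha$.
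\end{remark}

\section{Size of the remainder}\label{sec:remainder}

The formal computation of~\cite{GorVigSei}, which treats $u$ as a smooth function, gives a remainder $O(\hbar^2)$ in~\eqref{eq:main}. In~\cite{ColMarStr-21} the conjecture is stated with a remainder which is $O(\hbar^{3/2})$ in our notation. Neither bound is valid in general, because a kink of $u$ contributes at the order $\hbar^{4/3}$.

\begin{theorem}[A remainder of order at least $\hbar^{4/3}$]\label{thm:remainder}
Let $N=2$ and $d\geq1$. There is a radial, compactly supported probability density $\rho\in C^1(\R^d)$, with $\sqrt\rho$ Lipschitz, such that for all small $\hbar$
$$\cE_\hbar(\rho)\geq\cE_\hbar^B(\rho)\geq\OT(\rho)+\hbar\,\ZPO(\rho)+c\,\hbar^{4/3}.$$
\end{theorem}

\begin{proof}
\emph{Step 1. The density.}
Let $\cI=(1,3)$ and $\cJ=(5,9)$. Define a non-increasing function on $[1,9]$ by
$$T(r)=\begin{cases}7-\sgn(r-2)\big(1+|r-2|^{1/3}\big)&\text{for }1\leq r\leq3,\\ 8-r&\text{for }3\leq r\leq5,\\ 2-\sgn(r-7)\big(|r-7|-1\big)_+^3&\text{for }5\leq r\leq9.\end{cases}$$
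It jumps from $8$ to $6$ at $r=2$. Once this jump is filled in, its graph is symmetric with respect to the diagonal. We write $S$ for its restriction to $\cJ$. Take $0\leq f\in C_c^\infty(\cI)$ with $\int f^2=1$ and $f(2)>0$. Let $\rho$ be the radial density under which $|x|$ has the law
$$\tfrac12f(r)^2\,dr\ \text{ on }\cI,\qquad\tfrac12f(S(t))^2|S'(t)|\,dt\ \text{ on }\cJ.$$
It has the stated regularity, since $|S'(t)|=3(|t-7|-1)_+^2$. Put
$$u_0(r)=\frac1{16}-\int_4^r\frac{dr'}{(r'+T(r'))^2},\qquad V_0(r,t)=\frac1{r+t}-u_0(r)-u_0(t).$$
We have $V_0(4,4)=0$, and the derivative of $V_0$ along the filled graph vanishes. Hence
\begin{equation}\label{eq:V0}
V_0(r,t)=\int_{T(t)}^r\int_{T(r')}^t\frac{2}{(r'+t')^3}\,dt'\,dr'\geq0,
\end{equation}
with equality only on that graph.

For $x,y\in\R^d$ we write $r=|x|$, $t=|y|$, $\cos\theta=-x\cdot y/(rt)$, and
$$\lambda=\frac{rt}{(r+t)^3},\qquad\mu=\frac1{r^2}+\frac1{t^2}.$$
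From $|x-y|^2=(r+t)^2-2rt(1-\cos\theta)$ and convexity, we find for $r,t\in[1,9]$
\begin{equation}\label{eq:split}
\frac1{|x-y|}-u_0(r)-u_0(t)\geq V_0(r,t)+\lambda(1-\cos\theta).
\end{equation}
The two sides differ by $O(\theta^4)$ near $\theta=0$. It follows that the unique optimal plan is given by $y=-T(r)x/r$, and that $\ZPO(\rho)$ can be computed with the potential $u_0(|x|)$. For $r\in\cI\setminus\{2\}$, the non-zero eigenvalues of $H$ are a radial one, $2(|T'|+|T'|^{-1})/(r+T)^3$, and $\lambda\mu$ with multiplicity $d-1$. Therefore
$$\ZPO(\rho)=\int_\cI\big(e_{\rm rad}(r)+e_{\rm ang}(r,T(r))\big)f(r)^2\,dr,$$
where
$$e_{\rm rad}=\sqrt{\frac{|T'|+|T'|^{-1}}{(r+T)^3}}\leq C|r-2|^{-1/3},\qquad e_{\rm ang}=(d-1)\sqrt{\frac{\lambda\mu}2}.$$

\medskip
\noindent\emph{Step 2. Splitting the energy.}
Let $\Phi^2$, with $\Phi\geq0$, be a plan whose energy is at most $\cE^B_\hbar(\rho)+\hbar^2$. By Theorem~\ref{thm:main}, the right side of~\eqref{eq:split} has expectation $O(\hbar)$. As $V_0\geq c$ on $\cI^2\cup\cJ^2$, this set has probability $O(\hbar)$. Let
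$$\Omega=\{r\in\cI,\ t\in\cJ\},\qquad\langle F\rangle=2\int_\Omega F\,\Phi^2.$$
Under $\langle\cdot\rangle$, the laws of $r$ and $t$ are bounded above by $f^2dr$ and by its image under $T$, respectively. In both cases the missing mass is $O(\hbar)$.

By symmetry and~\eqref{eq:split}, the energy of $\Phi$ is at least $\OT(\rho)+E_{\rm rad}+E_{\rm ang}$, with
\begin{align*}
E_{\rm rad}&=2\int_\Omega\hbar^2\big(|\partial_r\Phi|^2+|\partial_t\Phi|^2\big)+V_0\Phi^2,\\
E_{\rm ang}&=2\int_\Omega\hbar^2|\nabla_{\rm ang}\Phi|^2+\lambda(1-\cos\theta)\Phi^2.
\end{align*}
Here $\nabla_{\rm ang}$ is the part of the gradient tangent to the two spheres. For a Lipschitz vector field $B$, completing a square and integrating by parts gives
\begin{equation}\label{eq:field}
\int_{\Omega\cap\{B\neq0\}}\hbar^2\Big|\frac{B}{|B|}\cdot\nabla\Phi\Big|^2\geq\int_\Omega\big(\hbar\dv B-|B|^2\big)\Phi^2.
\end{equation}
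There is no boundary term, because $\Phi$ vanishes near $\partial\Omega$.

We first take $B=-\sqrt{\lambda/(2\mu)}\,\nabla\cos\theta$, which is tangential. It satisfies $|B|^2=\frac\lambda2\sin^2\theta\leq\lambda(1-\cos\theta)$ and $\dv B=e_{\rm ang}\cos\theta$. Thus $E_{\rm ang}\geq\hbar\langle e_{\rm ang}\cos\theta\rangle$. Put $\tau=r-S(t)$. Since $|T'|\geq1/3$ on $\cI$, \eqref{eq:V0} gives $V_0\geq c\tau^2$ on $\Omega$. So $\langle|\tau|\rangle\leq C\sqrt\hbar$, and also $\langle1-\cos\theta\rangle\leq C\hbar$. Replacing $e_{\rm ang}(r,t)$ by $e_{\rm ang}(S(t),t)$, we conclude that
\begin{equation}\label{eq:angular}
E_{\rm ang}\geq\hbar\int_\cI e_{\rm ang}(r,T(r))f(r)^2\,dr-C\hbar^{3/2}.
\end{equation}

\medskip
\noindent\emph{Step 3. Radial energy away from the kink.}
On $\cI\times\cJ$ let
$$\sigma=|r-2|,\qquad v=\sgn(\tau)\sqrt{V_0},\qquad n=(n_1,n_2)=\frac{(1,|S'(t)|)}{\sqrt{1+S'(t)^2}}.$$
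The field $n$ is Lipschitz. By~\eqref{eq:V0}, the function $v$ is $C^1$ for $r\neq2$ and non-decreasing in both $r$ and $t$. We claim that
\begin{equation}\label{eq:slope}
n_1\partial_rv+n_2\partial_tv\geq e_{\rm rad}(r)-C\frac{|v|}\sigma.
\end{equation}
If $|\tau|\geq\sigma/2$, we keep in~\eqref{eq:V0} only the $r'$ with $|r'-r|\leq\sigma/2$. For these $|T'(r')|\geq c\sigma^{-2/3}$, and we get $V_0\geq c\sigma^{4/3}$. The right side of~\eqref{eq:slope} is then negative if $C$ is large enough, while the left side is non-negative.

If $|\tau|\leq\sigma/2$, put $p=|T'(r)|=\frac13\sigma^{-2/3}$ and $\kappa=2(r+T(r))^{-3}$. Write $\approx$ for equality up to a factor $\exp(O(|\tau|/\sigma))$. On the domain of integration in~\eqref{eq:V0} we have $|T'(r')|\approx p$ and $2(r'+t')^{-3}\approx\kappa$. Hence
$$V_0\approx\tfrac12\kappa p\tau^2,\quad\partial_rV_0\approx\kappa p\tau,\quad\partial_tV_0\approx\kappa\tau,\quad n_1\approx\frac p{\sqrt{1+p^2}},\quad n_2\approx\frac1{\sqrt{1+p^2}}.$$
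The left side of~\eqref{eq:slope} is thus $\approx\sqrt{\kappa(p+p^{-1})/2}=e_{\rm rad}(r)$. Since $e_{\rm rad}(r)|\tau|\leq C|v|$, the claim is proved.

Let $w=\hbar^{3/5}$ and $\beta=(1-w/\sigma)_+$. We use~\eqref{eq:field} with the radial field
$$B=\beta v\Big(n_1\frac xr,\ n_2\frac yt\Big).$$
For $\sigma>w$ we have $|\partial_r\beta|\leq1/\sigma$ and $1-\beta^2\geq w/\sigma$. So, by~\eqref{eq:slope},
$$\hbar\dv B+V_0-|B|^2\geq\hbar\beta e_{\rm rad}-C\hbar\frac{|v|}\sigma+\frac w\sigma v^2\geq\hbar\beta e_{\rm rad}-\frac{C\hbar^2}{w\sigma}.$$
We integrate this against the law of $r$. The cut-off $\beta$ costs $C\hbar w^{2/3}$, the missing mass costs $C\hbar^2w^{-1/3}$, and the last term costs $C\hbar^2w^{-1}|\log w|$. The contribution of $\{\sigma>w\}$ to $E_{\rm rad}$ is therefore at least
\begin{equation}\label{eq:bulk}
\hbar\int_\cI e_{\rm rad}(r)f(r)^2\,dr-C\hbar^{7/5}|\log\hbar|.
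\end{equation}

\medskip
\noindent\emph{Step 4. Radial energy at the kink.}
The region $\{\sigma<\hbar^{2/3}\}$ is contained in $\{\sigma<w\}$, and its radial energy has not been used yet. Because of the jump of $T$, \eqref{eq:V0} gives $V_0\geq c(r-2)_+$ for $t\geq7$ and $V_0\geq c(2-r)_+$ for $t\leq7$. By scaling, the first Neumann eigenvalue of $-\hbar^2\partial_r^2+c(r-2)_\pm$ on the interval $\{\sigma<\hbar^{2/3}\}$ is a positive multiple of $\hbar^{2/3}$. We apply this for fixed $y$ and $x/r$, the weight $r^{d-1}$ being bounded above and below. As $f(2)>0$, the region contributes to $E_{\rm rad}$ at least
$$c\,\hbar^{2/3}\big\langle\mathbf 1_{\{\sigma<\hbar^{2/3}\}}\big\rangle\geq c\,\hbar^{2/3}\big(c\,\hbar^{2/3}-C\hbar\big).$$
Adding~\eqref{eq:angular} and~\eqref{eq:bulk} completes the proof, since $4/3<7/5$.
\end{proof}

\begin{remark}
We do not know whether the $o(\hbar)$ in~\eqref{eq:main} can be replaced by some smaller power of $\hbar$, valid for all $\rho$. By Theorem~\ref{thm:remainder}, the exponent could not exceed $4/3$. We also do not know whether the logarithm in~\eqref{eq:statistics} is necessary for $d\geq3$.
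\end{remark}

\end{document}
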